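\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{openprob}{Open Problem}
\numberwithin{equation}{section}
\newcommand{\cG}{\mathcal G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}

\title{Green's Functions and Second Eigenvalue Multiplicity\\ in Graphs of Subpolynomial Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
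We prove that in a connected $n$-vertex graph of maximum degree $\Delta$ and average degree at most $d$, the second normalized adjacency eigenvalue has multiplicity at most $\Delta+O(n/\log_d^3 n)$. The implied constant is absolute and the edge weights are arbitrary. Thus the multiplicity is $o(n)$ whenever $\Delta=o(n)$ and $d=n^{o(1)}$, and neither condition can be relaxed. For simple $d$-regular graphs with $d\ge\log^3 n$, we also bound the number of eigenvalues in the interval around $\lambda_2$ studied by McKenzie, Rasmussen and Srivastava, optimally up to a constant factor. The multiplicity bound follows from a sharp local theorem: a Schr\"odinger matrix whose principal submatrices of order $s$ are positive definite has $O(n/\log_d^3 s)$ nonpositive eigenvalues. Its proof rests on an inequality for triples of Green's functions.
\end{abstract}

\tableofcontents

\section{Introduction}

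The top eigenvalue of a connected graph is simple, and one may ask how far from simple the next one can be. Jiang, Tidor, Yao, Zhang and Zhao \cite{JTYZZ} met this question in their work on equiangular lines. For the adjacency matrix $A$ of a connected graph of maximum degree $\Delta$, they bounded the multiplicity by $O(n\log\Delta/\log\log n)$. For the normalized adjacency matrix $\tilde A=D^{-1/2}AD^{-1/2}$, McKenzie, Rasmussen and Srivastava \cite{MRS} proved the following.

\begin{theorem}[\cite{MRS}]\label{thm:mrs}
Let $G$ be connected, with $n$ vertices and maximum degree $\Delta$, and put $t=\log_\Delta n$. The number of eigenvalues of $\tilde A$ in $[(1-\frac{\log t}{t})\lambda_2,\lambda_2]$, and hence the multiplicity of $\lambda_2$, is at most
$n\,\Delta^{7/5}(\log\log n)^{O(1)}/\log^{1/5}n$.
\end{theorem}

This gives no information once $\Delta\ge\log^{1/7}n$. Balla and Buci\'c \cite{BB} reached larger degrees for the unnormalized matrix of a simple graph, with the bound
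\[
\max\bigl\{n/\lambda_2^{1-o(1)},\ n/(\log_\Delta n)^{1-o(1)}\bigr\},
\]
which is sublinear when both $\lambda_2(A)$ and $\log_\Delta n$ are large.

We obtain a stronger multiplicity bound which holds in the whole range of degrees where one is possible. Graphs may have loops and arbitrary positive edge weights unless they are called simple. From now on the \emph{degree} of a vertex is its number of distinct neighbors other than itself, while $D$ still records weighted degrees. The letters $C,c$ denote positive absolute constants.

\begin{theorem}\label{thm:main}
Let $G$ be a connected weighted graph on $n\ge2$ vertices, with maximum degree $\Delta$ and average degree at most $d$, where $d\ge2$. Then the multiplicity of $\lambda_2(\tilde A)$ is at most
\[
\Delta+\frac{Cn}{(\log_d n)^3}.
\]
The same holds for $\lambda_2(A)$ and for the second smallest eigenvalue of $D-A$.
\end{theorem}

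In particular the multiplicity is $o(n)$ if $\Delta=o(n)$ and $d=n^{o(1)}$. Both conditions are needed. There are trees with multiplicity $\Delta-1$, and for every $\delta>0$ there are regular graphs of degree at most $n^\delta$ with multiplicity $\Omega_\delta(n)$ (Section \ref{sec:range}). Theorem \ref{thm:main} concerns the exact multiplicity, and in this generality it must: the interval in Theorem \ref{thm:mrs} can contain $n/3$ eigenvalues when $\Delta\ge\log n$.

The main step is a statement in which connectivity plays no role. A \emph{Schr\"odinger matrix} on a graph is a real symmetric matrix $M$ whose off-diagonal entries are negative on edges and zero elsewhere; its diagonal is arbitrary. An example is $\lambda I-\tilde A$. Let $N(M)$ be the number of eigenvalues of $M$ that are at most $0$.

\begin{theorem}\label{thm:local}
Let $d,s\ge2$, and let $M$ be a Schr\"odinger matrix on a graph with at most $n$ vertices and at most $dn$ edges. If every principal submatrix of $M$ of order at most $s$ is positive definite, then
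\[
N(M)\le \frac{Cn}{(\log_d s)^3}.
\]
\end{theorem}

This is optimal up to the value of $C$ for all integers $s\ge d\ge3$ (Section \ref{sec:girth}). It implies that if $\tilde A$ has $\delta n$ eigenvalues that are at least $\lambda$, then some set $S$ of at most $d^{C\delta^{-1/3}}$ vertices satisfies $\lambda_1(\tilde A_S)\ge\lambda$, with no loss in $\lambda$.

The exponent $3$ comes from an inequality for three Green's functions. For nonnegative functions $f,g$ and adjacent vertices $z,y$, put
\begin{equation}\label{eq:W}
\cW_{zy}(f,g)=\frac{\bigl(f(z)g(y)-f(y)g(z)\bigr)^2}{\max\{f(y)/f(z),\ g(y)/g(z)\}}
\end{equation}
if all four values are positive, and $\cW_{zy}(f,g)=0$ otherwise.

\begin{theorem}\label{thm:tripodintro}
Let $H$ be a positive definite Schr\"odinger matrix and $\cG=H^{-1}$. For any vertices $x_1,x_2,x_3$,
\[
\sum_z\frac{\cG(x_3,z)^2}{\cG(z,z)^2}\sum_{y\sim z}|H_{zy}|\,\cW_{zy}\bigl(\cG(x_1,\cdot),\cG(x_2,\cdot)\bigr)
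\le 8\,\cG(x_1,x_2)\,\cG(x_1,x_3)\,\cG(x_2,x_3).
\]
\end{theorem}

We prove this in Section \ref{sec:tripod}. In Section \ref{sec:flux} we sum it over triples of sources. This bounds the total \emph{flux} of a family of approximate null vectors of $M$, a quantity that measures how much the family turns along edges. In Section \ref{sec:mult} we use Brouwer's theorem to choose an inner product in which the flux controls the size of the family. That choice removes all dependence on the weights, and it yields Theorems \ref{thm:local} and \ref{thm:main}.

\begin{remark}[Higher eigenvalues]
The proof shows that $\lambda_{j+1}$ has multiplicity at most $j\Delta+Cn/\log_d^3(n/j)$; see Theorem \ref{thm:detailed}.
\end{remark}

\subsection{Intervals in graphs of high degree}

For simple graphs with a large second adjacency eigenvalue, the method also controls intervals.

\begin{theorem}\label{thm:window}
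Let $G$ be a simple graph on $n$ vertices with maximum degree $\Delta\ge2$ and $\lambda_2=\lambda_2(A)>0$. For $0<\theta<1$, the number of eigenvalues of $A$ in $[(1-\theta)\lambda_2,\lambda_2]$ is at most
\[
Cn\left(\theta^{3/2}+\frac1{(\log_\Delta n)^3}+\frac1{\lambda_2}\right).
\]
\end{theorem}

Suppose $G$ is $d$-regular and $t=\log_d n$ is large. Two stars centered at distance at least $4$ show that $\lambda_2\ge\sqrt d$. So if $d\ge t^3$, the interval of Theorem \ref{thm:mrs} contains $O(n(\log t/t)^{3/2})$ eigenvalues. Ramanujan graphs attain this order (Section \ref{sec:ram}). The corresponding bound in \cite{MRS} is $n\log^{1/2}d/\log^{1/4-o(1)}n$. Balla and Buci\'c noted a gap of about $\sqrt t$ between the interval version of their bound and the Ramanujan example of \cite{MRS}; Theorem \ref{thm:window} closes it when $\lambda_2\ge t^{3/2}$. Disjoint cliques show that the term $n/\lambda_2$ is needed. The proof is in Appendix \ref{app:window}.

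\subsection{Related work}

\paragraph{Eigenvalue Multiplicity.}
Haiman, Schildkraut, Zhang and Zhao \cite{HSZZ} constructed connected bounded degree graphs with second adjacency eigenvalue multiplicity $\Omega(\sqrt{n/\log n})$. They also showed that $n/\log\log n$ is the right order for an interval version of the bound in \cite{JTYZZ}. Fraczyk, Hayes, Sudan and Zhao \cite{FHSZ} extended that bound to unimodular random graphs. From \cite{JTYZZ,BB} we take the observation that a small subgraph with top eigenvalue above $\lambda_2$ can be deleted along with its neighbors. Our count of singular components in Section \ref{sec:mult} is in the spirit of van der Holst's lemma \cite{vdH}.

\paragraph{Small Sets.}
The results of \cite{ABS,LOT} produce small sets of low expansion from many large eigenvalues, at the cost of a factor in the Laplacian eigenvalue. Lemma \ref{lem:nash} uses the $\ell^1$ versus $\ell^2$ truncation familiar from \cite{ABS}.

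\paragraph{Green's Functions.}
Gou\"ezel and Lalley \cite{GL} obtained the exponent $3/2$ for random walks on Fuchsian groups by comparing the second derivative of the Green's function with the cube of the first. Theorem \ref{thm:tripodintro} supplies one direction of a comparison of this kind without any geometric hypothesis. We also use regular splittings \cite{Varga} and localization by Chebyshev polynomials \cite{Carne}. The normalization in Lemma \ref{lem:fixed} was suggested by Forster's isotropic position \cite{Forster}.

\subsection{Notation}

\paragraph{Vectors and Matrices.}
We write $\one_z$ for the indicator of a vertex, $x^\pm=\max(\pm x,0)$, and $M_S$ for a principal submatrix. Vectors and matrices indexed by $S$, including inverses, are padded with zeros. The symbols $\le$ and $\preceq$ denote the entrywise and semidefinite orders. For a function $f$ on the vertex set $V$, $|f|$ is its pointwise absolute value; for the vectors attached to vertices in Section \ref{sec:flux}, $|\cdot|$ is Euclidean length. Sums over $\{z,y\}$ run over unordered edges.

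\paragraph{The Maximum Principle.}
Let $H$ be symmetric with nonpositive off-diagonal entries. If $H_S\succ0$, then $H_S^{-1}\ge0$. Hence a function with $f\ge0$ off $S$ and $Hf\ge0$ on $S$ is nonnegative, and $H_{S'}^{-1}\le H_S^{-1}$ for $S'\subseteq S$. Expanding both sides gives the classical ground state identity
\begin{equation}\label{eq:ground}
\ip{\varphi f}{H(\varphi f)}=\ip{\varphi^2f}{Hf}+\sum_{\{z,y\}}|H_{zy}|f(z)f(y)\bigl(\varphi(z)-\varphi(y)\bigr)^2 .
\end{equation}

\section{Lower Bounds on Green's Functions}\label{sec:tripod}

In this section $H$ is a Schr\"odinger matrix, and $\cG^S=H_S^{-1}$ whenever $H_S\succ0$. We prove a form of Theorem \ref{thm:tripodintro} in which the three functions have different domains. This will let us use it when $H$ is only locally positive definite.

\begin{theorem}[Tripod Inequality]\label{thm:tripod}
Suppose $H_W\succ0$ and $S_1,S_2,S_3\subseteq W$. For vectors $\mu_1,\mu_2,\mu_3\ge0$, put $g_i=\cG^{S_i}\mu_i$ and $[i,j]=\ip{\mu_i}{\cG^W\mu_j}$. Then
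\[
\sum_{z\in S_3}\left(\frac{g_3(z)}{\cG^{S_3}_{zz}}\right)^2\sum_{y\sim z}|H_{zy}|\,\cW_{zy}(g_1,g_2)\le 8\,[1,2]\,[1,3]\,[2,3].
\]
\end{theorem}

The proof uses the following form of Harnack's inequality.

\begin{lemma}\label{lem:harnack}
Suppose $H_S\succ0$, $z\in S$, $f\ge0$, and $Hf\ge0$ on $S$. Put $f^\perp=f-f(z)\,\cG^S\one_z/\cG^S_{zz}$. Then
\[
f^\perp\ge0\qquad\text{and}\qquad \sum_{y\sim z}|H_{zy}|f^\perp(y)\le f(z)/\cG^S_{zz}.
\]
\end{lemma}

\begin{proof}
The function $f^\perp$ vanishes at $z$, is nonnegative off $S$, and satisfies $Hf^\perp\ge0$ on $S\setminus\{z\}$. So it is nonnegative. The sum equals $-(Hf^\perp)(z)=f(z)/\cG^S_{zz}-(Hf)(z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tripod}]
\emph{Step 1.} Apply Lemma \ref{lem:harnack} to $\cG^W\mu_i\ge g_i$ on $S_3$, and pair the inequality $f^\perp\ge0$ with $\mu_3$. This gives
\begin{equation}\label{eq:step1}
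g_i(z)\,g_3(z)/\cG^{S_3}_{zz}\le[i,3]\qquad(z\in S_3,\ i=1,2).
\end{equation}
If $[1,3]$ or $[2,3]$ vanishes, so does the left side of the theorem. Otherwise we may scale $\mu_1,\mu_2$ so that $[1,3]=[2,3]=1$.

\medskip\noindent\emph{Step 2.} Let $f=g_1+g_2$, and let $\varphi=g_1/f$ where $f>0$ and $\varphi=0$ elsewhere. By \eqref{eq:ground},
\[
\Sigma:=\sum_{\{z,y\}:\,f(z)f(y)>0}|H_{zy}|\frac{(g_1(z)g_2(y)-g_1(y)g_2(z))^2}{f(z)f(y)}
=\ip{\varphi g_2}{Hg_1}-\ip{\varphi g_1}{Hg_2}.
\]
Since $\varphi$ is supported in $S_1$, where $Hg_1=\mu_1$, the first term is at most $\ip{g_2}{\mu_1}$. The vector $\mu_2-Hg_2$ is nonnegative and $0\le\varphi g_1\le\cG^W\mu_1$. Therefore
\[
-\ip{\varphi g_1}{Hg_2}\le\ip{\cG^W\mu_1}{\mu_2-Hg_2}=[1,2]-\ip{\mu_1}{g_2}.
\]
Hence $\Sigma\le[1,2]$.

\medskip\noindent\emph{Step 3.} Suppose $z\in S_3$ and $\cW_{zy}(g_1,g_2)>0$. The ratio $f(y)/f(z)$ is at most the maximum in \eqref{eq:W}, so the term of $\Sigma$ at $\{z,y\}$ is at least $|H_{zy}|\cW_{zy}(g_1,g_2)/f(z)^2$. By \eqref{eq:step1}, $1/f(z)\ge g_3(z)/(2\cG^{S_3}_{zz})$. Each edge has two orientations, and the theorem follows.
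\end{proof}

The next lemma relates $\cW$ to angles.

\begin{lemma}\label{lem:angle}
Let $(g_\alpha)$ be nonnegative functions, each positive at both or neither of the adjacent vertices $z,y$. Suppose the vectors $x=(g_\alpha(z))_\alpha$ and $x'=(g_\alpha(y))_\alpha$ are nonzero, and let $\kappa$ be the cosine of their angle. Then
\[
\ip x{x'}(1-\kappa)\le\sum_{\alpha,\beta}\left(\frac{\cW_{zy}(g_\alpha,g_\beta)}{|x|^2}+\frac{\cW_{yz}(g_\alpha,g_\beta)}{|x'|^2}\right).
\]
\end{lemma}

\begin{proof}
Discard the zero coordinates. By homogeneity assume $|x|=|x'|=1$. Put $r_\alpha=x'_\alpha/x_\alpha$ and $\sigma_\alpha=\min(r_\alpha,1/r_\alpha)$. Then $1/\max(r_\alpha,r_\beta)+\min(r_\alpha,r_\beta)\ge\sigma_\alpha$, so the right side is at least
\begin{align*}
\sum_\alpha\sigma_\alpha\sum_\beta(x_\alpha x'_\beta-x'_\alpha x_\beta)^2
&=\sum_\alpha\sigma_\alpha(x_\alpha^2+x_\alpha'^2-2\kappa x_\alpha x'_\alpha)\\
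&\ge(1-\kappa)\sum_\alpha\sigma_\alpha(x_\alpha^2+x_\alpha'^2)\ge(1-\kappa)\sum_\alpha x_\alpha x'_\alpha.\qedhere
\end{align*}
\end{proof}

\section{Flux of Approximate Eigenvectors}\label{sec:flux}

Let $0<\eps\le1/10$. It will eventually be a small absolute constant; until it is fixed, no constant $C$ depends on it. Given $0<\eta\le\eps^4$ and $\Lambda\ge1$, put
\[
K=2+\log_2(1/\eps),\qquad k=\lceil K/\sqrt\eta\,\rceil,\qquad L=(10\Lambda)^{2k}\ge\eta^{-2}.
\]
With $T_j$ the Chebyshev polynomials, define polynomials
\[
\chi(x)=\frac{xT_{k-1}(x)}{(1+\eta)T_{k-1}(1+\eta)},\qquad q(x)=\frac{\eta\,(1-\chi(x))}{1+\eta-x},\qquad p(x)=xq(x).
\]
Since $T_{k-1}(1+\eta)\ge\frac12(1+\sqrt\eta)^{k-1}\ge1/\eps$, we have $|\chi|\le\eps$ and $|q|\le2$ on $[-1,1]$. On $[1,\infty)$ the function $\chi$ is convex, so its difference quotient $q/\eta$ is increasing. It follows that
\begin{equation}\label{eq:plarge}
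p\ge1/4\quad\text{on }[1-\eta,\infty).
\end{equation}

Call $P=\sum_jP_jx^j$ \emph{tame} if $\deg P<k$ and $|P|\le2$ on $[-1,1]$. Both $q$ and $\chi(x)/x$ are tame. The Chebyshev coefficients of a tame polynomial are at most $4$ in absolute value, and the absolute values of the coefficients of $T_j$ sum to at most $3^j$. Hence
\begin{equation}\label{eq:tame}
\sum_j|P_j|\Lambda^{j+1}\le2(3\Lambda)^k\le\sqrt L/2 .
\end{equation}

Let $M$ be a Schr\"odinger matrix and write $a_{zy}=-M_{zy}$ for $z\ne y$. A \emph{splitting} is a decomposition $M=Q-B$ with $Q\succ0$, $B$ symmetric, $B\ge0$, and $B_{zy}\le a_{zy}$ for $z\ne y$. Thus $Q$ has nonpositive off-diagonal entries. The matrix $R=Q^{-1}B$ is nonnegative and is self-adjoint for the norm $\|f\|^2=\ip f{Qf}$. As $M=Q(I-R)$, the number of eigenvalues of $R$ in $[1,\infty)$ is $N(M)$.

The vectors $f_\alpha=Q^{-1/2}\one_\alpha$, $\alpha\in V$, form an orthonormal basis for this norm. They are nonnegative, because $Q^{-1/2}$ is a positive multiple of $\int_0^\infty(Q+xI)^{-1}x^{-1/2}dx$. Define
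\[
\psi_\alpha=p(R)f_\alpha,\qquad \Gamma=\sum_\alpha\psi_\alpha\psi_\alpha^T=p(R)^2Q^{-1},\qquad X=\sum_\alpha\|\psi_\alpha\|^2=\tr p(R)^2=\tr(Q\Gamma).
\]
By \eqref{eq:plarge}, $R$ has at most $16X$ eigenvalues in $[1-\eta,\infty)$.

Given $\zeta>0$, attach to each vertex the vector $v_z=(\psi_\alpha(z))_\alpha\oplus\zeta\one_z$ and its normalization $\hat v_z=v_z/|v_z|$. The second summand only serves to keep $v_z$ away from zero. For an edge $\{z,y\}$ put
\[
\kappa_{zy}=\ip{\hat v_z}{\hat v_y}=\frac{\Gamma_{zy}}{|v_z||v_y|},\qquad
w_{zy}=a_{zy}(1-\kappa_{zy}^+)\,\Gamma_{zy}^+,\qquad
F_{zy}=a_{zy}(1-\kappa_{zy}^+)\,|v_z||v_y|.
\]
We call $w_{zy}$ the \emph{flux} of the edge. Our hypotheses are as follows.
\begin{itemize}
\item[(H1)] The graph has at most $n$ vertices, at most $dn$ edges and maximum degree at most $L$, and $M_S\succeq0$ whenever $|S|\le L^{200}$.
\item[(H2)] There is a positive vector $h$ with $Bh\le\Lambda Qh$ such that $\pi_z:=h_z(Qh)_z\in[1/L,L]$ for all $z$.
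\item[(H3)] $\zeta^2Q_{zz}\le2\eta^2$ for all $z$, and $B_{zy}\ge a_{zy}(1-\kappa_{zy}^+)$ for all edges.
\end{itemize}

\begin{prop}[Flux Bound]\label{prop:flux}
Assume (H1)--(H3) and $X\ge n\eta^{3/2}$, and put $Z=(n^2\eta^3X)^{1/3}$. Then
\begin{equation}\label{eq:small}
\sum_z|(M\Gamma)_{zz}|+\sum_{\{z,y\}}B_{zy}\Gamma_{zy}^-\le C\eps X.
\end{equation}
Moreover, there are Euclidean vectors $(E_z)_{z\in V}$ with
\begin{equation}\label{eq:energy}
\sum_{z,y\in V}Q_{zy}\ip{E_z}{E_y}\le C\eps^2X
\end{equation}
and the following property. Call a vertex \emph{good} if $|E_z|\le10^{-3}|v_z|$. Call an edge \emph{good} if both of its ends are good and
\begin{equation}\label{eq:goodedge}
\left|\frac{E_z}{|v_z|}-\frac{E_y}{|v_y|}\right|\le10^{-2}\,|\hat v_z-\hat v_y|.
\end{equation}
Then
\begin{equation}\label{eq:flux}
\sum_{\{z,y\}\ \mathrm{good}}w_{zy}\le CZ+C\eps X,\qquad \sum_{\{z,y\}\ \mathrm{good}}F_{zy}\le C\sqrt d\,Z.
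\end{equation}
\end{prop}

We need two lemmas, both under (H1) and (H2). Put
\[
\|f\|_1=\ip{|f|}{Qh},\qquad \|f\|_*^2=\|f\|^2+L^{-198}\|f\|_1^2 .
\]
By \eqref{eq:ground},
\begin{equation}\label{eq:Qform}
\|f\|^2=\sum_{\{z,y\}}|Q_{zy}|h_zh_y\left(\frac{f(z)}{h_z}-\frac{f(y)}{h_y}\right)^2+\sum_z\pi_z\frac{f(z)^2}{h_z^2}.
\end{equation}
Consequently $\|(|f|-\tau h)^+\|\le\|f\|$ for $\tau\ge0$, and
\begin{equation}\label{eq:basic}
(Q^{-1})_{zz}\le h_z^2/\pi_z,\qquad \|f\|_1^2\le L\,|\supp f|\,\|f\|^2 .
\end{equation}
Since $Bh\le\Lambda Qh$, the operator $R$ has norm at most $\Lambda$ for both $\|\cdot\|$ and $\|\cdot\|_1$. Also $\sum_\alpha\|f_\alpha\|_1^2=\|h\|^2\le nL$.

\begin{lemma}\label{lem:nash}
For all $f,f'$ we have $\ip{|f|}{B|f'|}\le2\|f\|_*\|f'\|_*$.
\end{lemma}

\begin{proof}
Let $f\ge0$ be nonzero, and put $\tau=L^{-199}\|f\|_1$ and $f_1=(f-\tau h)^+$. Each vertex of $\supp f_1$ contributes at least $\tau/L$ to $\|f\|_1$, so $|\supp f_1|\le L^{200}$. By (H1), $\ip{f_1}{Bf_1}\le\|f_1\|^2\le\|f\|^2$. Also
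\[
\ip f{Bf}-\ip{f_1}{Bf_1}=\ip{f+f_1}{B(f-f_1)}\le2\tau\ip f{Bh}\le2\tau\Lambda\|f\|_1 .
\]
Thus $\ip f{Bf}\le\|f\|_*^2$. Apply this to $|f|/\|f\|_*+|f'|/\|f'\|_*$.
\end{proof}

Put $\mu_\alpha=Bf_\alpha\ge0$, $R_S=Q_S^{-1}B_S$ and $\cA=\{\alpha:\|f_\alpha\|_1\le L^2\}$. At most $nL^{-3}$ indices lie outside $\cA$.

\begin{lemma}[Localization]\label{lem:loc}
There are sets $S_\alpha$, $\alpha\in\cA$, each of size at most $L^{12}$ and with each vertex in at most $L^{12}$ of them, such that for every $S\supseteq S_\alpha$ and every tame $P$,
\[
\|P(R)Rf_\alpha-P(R_S)Q_S^{-1}\mu_\alpha\|\le1/L .
\]
\end{lemma}

\begin{proof}
Let $\tau=L^{-5}$ and $u_{\alpha,j}=R^jf_\alpha$. Let $S_\alpha$ consist of the $z$ with $u_{\alpha,j}(z)>\tau h_z$ for some $1\le j\le k$. By \eqref{eq:Qform}, each such $z$ contributes at least $\tau^2/L$ to $\sum_j\|u_{\alpha,j}\|^2\le L$. Hence $|S_\alpha|\le L^{12}$. For a fixed $z$, \eqref{eq:basic} gives
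\[
\sum_j\sum_\alpha u_{\alpha,j}(z)^2=\sum_j\|R^jQ^{-1}\one_z\|^2\le L\,(Q^{-1})_{zz}\le L^2h_z^2,
\]
so $z$ lies in at most $L^{12}$ of the sets.

Fix $\alpha$ and $S$. Write $u_j=u_{\alpha,j}$, $u_j^S=R_S^{j-1}Q_S^{-1}\mu_\alpha$ and $\delta_j=u_j-u_j^S\ge0$, with $\delta_0=0$. We have $\delta_j\le\tau h$ off $S$ and $Q\delta_j=B\delta_{j-1}\ge0$ on $S$. The maximum principle and induction give $\delta_j\le\tau\Lambda^{j-1}h$. Since $Qu_j\ge0$,
\[
\|\delta_j\|^2=\ip{\delta_j}{Qu_j}-\ip{Q\delta_j}{u^S_j}\le\tau\Lambda^{j-1}\|u_j\|_1\le\Lambda^{2j}L^{-3}.
\]
Now use \eqref{eq:tame}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:flux}]
We first approximate each $\psi_\alpha$ by Green's functions on small domains. We then apply the tripod inequality to these functions and transfer the result back to the vectors $v_z$. Throughout we use $n/L\le n\eta^2\le\eps^2X$.

\medskip\noindent\emph{Step 1: local Green's functions.}
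Let $H=M+\eta Q$. This is a Schr\"odinger matrix on the same graph, with $|H_{zy}|\ge a_{zy}$. If $|S|\le L^{200}$, then $H_S\succeq\eta Q_S$, and the nonnegative matrix $R_S$ has spectrum in $[-1,1]$.

Set $S_\alpha=\emptyset$ for $\alpha\notin\cA$. Say that two vertices are \emph{linked} if they are equal, adjacent, or in a common $S_\alpha$. The set $N_z$ of vertices linked to $z$ has size at most $L^{25}$. For $r=0,2,4$, let $S_{\alpha,r}$ be the set of vertices within $r$ links of $S_\alpha$, so that $|S_{\alpha,r}|\le L^{112}$. Put
\[
g_{\alpha,r}=\eta\,\cG^{S_{\alpha,r}}\mu_\alpha\ge0,\qquad g_\alpha=g_{\alpha,2}.
\]
For $S=S_{\alpha,r}$ we have $q(R_S)Q_S^{-1}\mu_\alpha=(I-\chi(R_S))g_{\alpha,r}$. So Lemma \ref{lem:loc} gives
\[
\|\psi_\alpha-g_{\alpha,r}\|\le\eps\|g_{\alpha,r}\|+1/L,\qquad\text{hence}\qquad\|\psi_\alpha-g_{\alpha,r}\|\le2\eps\|\psi_\alpha\|+2/L\qquad(\alpha\in\cA).
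\]
By \eqref{eq:tame}, every $\alpha$ satisfies $\|\psi_\alpha\|^2\le L$ and $\|\psi_\alpha\|_1^2\le L\|f_\alpha\|_1^2$. By \eqref{eq:basic}, $\|g_{\alpha,r}\|_1^2\le L^{113}\|g_{\alpha,r}\|^2$. Summing over $\alpha$, we obtain
\begin{equation}\label{eq:approx}
\sum_\alpha\|\psi_\alpha-g_{\alpha,r}\|_*^2\le C\eps^2X,\qquad\sum_\alpha\bigl(\|\psi_\alpha\|_*^2+\|g_{\alpha,r}\|_*^2\bigr)\le CX.
\end{equation}
Define
\[
E_z=\bigl(\psi_\alpha(z)-g_{\alpha,2}(z)\bigr)_\alpha\oplus\bigl(\psi_\alpha(z)-g_{\alpha,0}(z)\bigr)_\alpha\oplus\zeta\one_z .
\]
Then \eqref{eq:energy} follows from \eqref{eq:approx} and (H3).

We record one more estimate. If $\cJ\subseteq\cA$, $|\cJ|\le L^{124}$ and $|\supp f|\le L^{112}$, then
\begin{equation}\label{eq:bessel}
\sum_{\alpha\in\cJ}\ip{\mu_\alpha}f^2\le16\|f\|^2 .
\end{equation}
Indeed, let $f'=\sum_{\alpha\in\cJ}x_\alpha f_\alpha$ with $\sum x_\alpha^2=1$. Then $\|f'\|=1$ and $\|f'\|_1\le L^{64}$, so $\|f'\|_*^2\le2$. Also $\|f\|_*^2\le2\|f\|^2$. Lemma \ref{lem:nash} gives $\ip{Bf'}f\le4\|f\|$.

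\medskip\noindent\emph{Step 2: proof of \eqref{eq:small}.}
The definition of $q$ gives $(1+\eta)(q-p)=\eta(1-\chi-p)$. Hence $M\psi_\alpha=Br_\alpha$, where
\[
r_\alpha=(q(R)-p(R))f_\alpha=\frac\eta{1+\eta}\bigl(f_\alpha-\chi(R)f_\alpha-\psi_\alpha\bigr).
\]
For $\alpha\in\cA$ and $S=S_\alpha$, \eqref{eq:bessel} gives $\|Q_S^{-1}\mu_\alpha\|\le4$. So $\|\chi(R)f_\alpha\|\le5$ by Lemma \ref{lem:loc}. For the other indices, and for the norm $\|\cdot\|_1$, use \eqref{eq:tame} as in Step 1. This yields $\sum_\alpha\|r_\alpha\|_*^2\le C\eta^2(n+X)\le C\eps^2X$. By Lemma \ref{lem:nash} and Cauchy--Schwarz,
\[
\sum_z|(M\Gamma)_{zz}|\le\sum_\alpha\ip{|\psi_\alpha|}{B|r_\alpha|}\le C\eps X.
\]

Let $I_z=\{\alpha:S_\alpha\cap N_z\ne\emptyset\}$. For an edge $\{z,y\}$, put
\[
\tilde\Gamma_{zy}=\sum_{\alpha\in I_z\cap I_y}g_\alpha(z)g_\alpha(y)\ge0 .
\]
If $\alpha\notin I_z\cap I_y$, then $g_{\alpha,0}$ vanishes at both $z$ and $y$. So, with $e_\alpha=|\psi_\alpha-g_{\alpha,2}|+|\psi_\alpha-g_{\alpha,0}|$ and $m_\alpha=|\psi_\alpha|+g_\alpha$, we have
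$|\Gamma_{zy}-\tilde\Gamma_{zy}|\le\sum_\alpha(e_\alpha(z)m_\alpha(y)+m_\alpha(z)e_\alpha(y))$. Lemma \ref{lem:nash} and \eqref{eq:approx} now give
\begin{equation}\label{eq:gammadiff}
\sum_{\{z,y\}}B_{zy}|\Gamma_{zy}-\tilde\Gamma_{zy}|\le C\eps X.
\end{equation}
This completes the proof of \eqref{eq:small}.

\medskip\noindent\emph{Step 3: summing the tripod inequality.}
Define
\[
\gamma_z=\cG^{N_z}_{zz},\qquad \xi_z=\frac{|v_z|^2}{\gamma_z},\qquad
\omega_{zy}=\frac{a_{zy}}{|v_z|^2}\sum_{\alpha,\alpha'\in I_z}\cW_{zy}(g_\alpha,g_{\alpha'}),\qquad\omega_z=\sum_{y\sim z}\omega_{zy}.
\]
Fix an index $\beta$, and put $W=S_{\beta,4}$ and $\cJ=\bigcup_{z\in S_\beta}I_z$. For $\alpha\in\cJ$ we have $\emptyset\ne S_\alpha\subseteq S_{\alpha,2}\subseteq W$, so $|\cJ|\le L^{124}$. For $z\in S_\beta$ we have $S_\beta\subseteq N_z$, so $\cG^{S_\beta}_{zz}\le\gamma_z$. Apply Theorem \ref{thm:tripod} to $g_\alpha,g_{\alpha'},g_{\beta,0}$ and sum over $\alpha,\alpha'\in\cJ$. The result is
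\[
\sum_z\frac{g_{\beta,0}(z)^2}{\gamma_z^2}\,|v_z|^2\omega_z\le8\eta^4\ip\nu{\cG^W\nu},\qquad\text{where }\nu=\sum_{\alpha\in\cJ}\ip{\mu_\alpha}{g_{\beta,4}}\mu_\alpha .
\]
For $f=\cG^W\nu$, \eqref{eq:bessel} gives $\eta\|f\|^2\le\ip\nu f\le16\|g_{\beta,4}\|\|f\|$. So the right side is at most $C\eta^3\|g_{\beta,4}\|^2$. If $z$ is good, then $\sum_\beta g_{\beta,0}(z)^2\ge|v_z|^2/2$. Summing over $\beta$ therefore gives
\begin{equation}\label{eq:cubic}
\sum_{z\ \mathrm{good}}\xi_z^2\,\omega_z\le C\eta^3X .
\end{equation}

If $\alpha\in I_z$, then $N_z\subseteq S_{\alpha,2}$. So Lemma \ref{lem:harnack} applies to $g_\alpha$ with $S=N_z$; write $g_\alpha^\perp$ for the function it provides. When $\cW_{zy}(g_\alpha,g_{\alpha'})>0$, the inequality $(r-r')^2/\max(r,r')\le|r-r'|$ gives
\[
\cW_{zy}(g_\alpha,g_{\alpha'})\le g_\alpha(z)^2g_{\alpha'}(z)^2\left(\frac{g_\alpha^\perp(y)}{g_\alpha(z)}+\frac{g_{\alpha'}^\perp(y)}{g_{\alpha'}(z)}\right).
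\]
Thus $\sum_ya_{zy}\cW_{zy}(g_\alpha,g_{\alpha'})\le2g_\alpha(z)^2g_{\alpha'}(z)^2/\gamma_z$. It follows that $\omega_z\le3\xi_z$ for good $z$. Combining this with \eqref{eq:cubic} and H\"older's inequality,
\begin{equation}\label{eq:holder}
\sum_{z\ \mathrm{good}}\omega_z\le C\sum_{z\ \mathrm{good}}(\xi_z^2\omega_z)^{1/3}\le CZ,\qquad
\sum_{z\ \mathrm{good}}\xi_z\omega_z\le C\sum_{z\ \mathrm{good}}(\xi_z^2\omega_z)^{2/3}\le\frac{CZ^2}n .
\end{equation}

\medskip\noindent\emph{Step 4: proof of \eqref{eq:flux}.}
Fix a good edge $\{z,y\}$. Let $\tilde v_z$ have coordinates $g_\alpha(z)$ for $\alpha\in I_z\cap I_y$ and zeros elsewhere, and define $\tilde v_y$ likewise. Let $\tilde\kappa$ be the cosine of their angle, and put
\[
\tilde w=a_{zy}(1-\tilde\kappa)\tilde\Gamma_{zy},\qquad\tilde F=a_{zy}(1-\tilde\kappa)|\tilde v_z||\tilde v_y| .
\]

We first compare $\tilde\kappa$ with $\kappa_{zy}$. The vectors $v_z-\tilde v_z$ and $v_y-\tilde v_y$ arise from $E_z$ and $E_y$ by selecting the same coordinates. Put $x=\tilde v_z/|v_z|$, $x'=\tilde v_y/|v_y|$ and $\delta=|\hat v_z-\hat v_y|$. Then $x$ and $x'$ are within $10^{-3}$ of $\hat v_z$ and $\hat v_y$, and $x-x'$ is within $\delta/100$ of $\hat v_z-\hat v_y$. Since $|x|^2-|x'|^2=\ip{x-x'}{x+x'}$ and $\ip{\hat v_z-\hat v_y}{\hat v_z+\hat v_y}=0$, we get $\bigl||x|-|x'|\bigr|\le\delta/50$. Therefore
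\[
2|x||x'|(1-\tilde\kappa)=|x-x'|^2-(|x|-|x'|)^2\ge0.97\,\delta^2=0.97\cdot2(1-\kappa_{zy}).
\]
So $1-\kappa_{zy}\le2(1-\tilde\kappa)$. Using (H3), we conclude that
\begin{equation}\label{eq:transfer}
w_{zy}\le2\tilde w+B_{zy}|\Gamma_{zy}-\tilde\Gamma_{zy}|,\qquad F_{zy}\le4\tilde F .
\end{equation}

For $\alpha\in I_z\cap I_y$, Lemma \ref{lem:harnack} at $z$ and at $y$ shows that $g_\alpha$ is positive at both vertices or at neither. Lemma \ref{lem:angle} thus gives $\tilde w\le2(\omega_{zy}+\omega_{yz})$. With \eqref{eq:gammadiff}, \eqref{eq:holder} and \eqref{eq:transfer}, this proves the first half of \eqref{eq:flux}.

For the second half, note that $\tilde v_y$ is a multiple of $\tilde v_z$ plus the vector with coordinates $g_\alpha^\perp(y)$. Each of these lies between $0$ and $\min\{g_\alpha(y),\,g_\alpha(z)/(a_{zy}\gamma_z)\}$. Hence
\[
|\tilde v_z|^2|\tilde v_y|^2(1-\tilde\kappa^2)\le|\tilde v_z|^2\sum_{\alpha\in I_z\cap I_y}g_\alpha^\perp(y)^2\le\frac{2\xi_z\tilde\Gamma_{zy}}{a_{zy}} .
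\]
As $\tilde\kappa\ge0$, it follows that $\tilde F^2\le2\xi_z\tilde w$. The same holds with $y$ in place of $z$, so $\tilde F^2\le4(\xi_z\omega_{zy}+\xi_y\omega_{yz})$. Cauchy--Schwarz over at most $dn$ edges, together with \eqref{eq:holder}, finishes the proof.
\end{proof}

\section{Bound on Eigenvalue Multiplicity}\label{sec:mult}

To use Proposition \ref{prop:flux} we need a splitting for which $X$ is controlled by the sums of $w$ and $F$. Write
\[
w_z=\sum_{y\sim z}w_{zy},\qquad F_z=\sum_{y\sim z}F_{zy},\qquad \varrho_z=M_{zz}|v_z|^2-\sum_{y\sim z}a_{zy}\Gamma_{zy}^+ .
\]

\begin{lemma}[Balanced Splitting]\label{lem:fixed}
Suppose $\Lambda\ge4$ and no principal submatrix of $M$ is singular. Then there are a splitting and a number $\zeta>0$ satisfying (H2) with $h_z=|v_z|$, and (H3), such that $\zeta^2|M_{zz}|\le\eta^2$ and
\begin{equation}\label{eq:balanced}
B_{zy}=a_{zy}(1-\kappa_{zy}^+)\ \text{ on edges},\qquad \pi_z=\eta^2+w_z+\frac{2F_z}\Lambda+2|\varrho_z|+\varrho_z .
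\end{equation}
\end{lemma}

\begin{proof}
Let $\cK$ be the set of symmetric $B\ge0$ such that $B_{zy}\le a_{zy}$ for $z\ne y$ and $\Lambda(M+B)-B\succeq0$. It is closed and convex, and it contains large multiples of $I$.

We claim that $Q=M+B$ is positive definite, uniformly over $B\in\cK$. The least eigenvalue of $Q$ has a nonnegative unit eigenvector $f$, and $\ip f{Qf}\ge\ip f{Bf}/\Lambda\ge0$. Suppose this eigenvalue tends to $0$ along a sequence $B_i\in\cK$. Pass to a subsequence on which the eigenvectors $f_i$ converge to some $f$, with support $S$. Then $\ip{f_i}{B_if_i}\to0$, so $\ip f{Mf}=0$ and $(B_i)_S\to0$. The latter forces $M_S\succeq0$. Thus $M_S$ is singular, a contradiction.

So each $B\in\cK$ gives a splitting. The spectral radius of $R$ is at most $\Lambda$ by the Perron--Frobenius theorem, and \eqref{eq:tame} gives
\begin{equation}\label{eq:gammazz}
\Gamma_{zz}\le(L/4)(Q^{-1})_{zz}.
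\end{equation}
In particular $\Gamma$ is bounded on $\cK$. Fix $0<\zeta\le1$. From $B\in\cK$ compute $h_z=|v_z|\ge\zeta$, and define a matrix $B'$, supported on the edges and the diagonal, by
\[
B'_{zy}=a_{zy}(1-\kappa_{zy}^+),\qquad B'_{zz}=\frac{b_z}{h_z^2},\qquad b_z=\eta^2+w_z+\frac{2F_z}\Lambda+2|\varrho_z| .
\]
Then $\pi'_z:=h_z((M+B')h)_z$ equals $b_z+\varrho_z$. So $b_z\le2\pi'_z$ and $F_z\le\Lambda\pi_z'/2$, and hence
\[
h_z(B'h)_z=b_z+F_z\le\Lambda\pi'_z .
\]
By \eqref{eq:ground}, $\Lambda(M+B')-B'\succeq0$. Thus $B'\in\cK$.

Each of $w_z$, $F_z$, $|\varrho_z|$ is $O(h_z)$, where in this proof implied constants may depend on anything except $B$ and $\zeta$. Therefore $B'_{zz}\le\eta^2/\zeta^2+O(1/\zeta)$. So $B\mapsto B'$ is a continuous map from $\cK$ into a bounded subset of $\cK$, and by Brouwer's theorem it has a fixed point.

At the fixed point \eqref{eq:balanced} holds, $Bh\le\Lambda Qh$, and $\zeta^2Q_{zz}\le\eta^2+O(\zeta)$. For small $\zeta$ this gives (H3) and $\zeta^2|M_{zz}|\le\eta^2$. Finally $\pi_z\ge\eta^2\ge1/L$. In the other direction, \eqref{eq:Qform} and \eqref{eq:gammazz} give $\pi_z\le h_z^2/(Q^{-1})_{zz}\le L/4+\zeta^2Q_{zz}\le L$.
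\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:local}]
Put $t=\log_ds$, $\Lambda=4d$ and $\eta=(8000K/t)^2$. Once $\eps$ is fixed, the theorem is trivial for $\eta>\eps^4$, so assume $\eta\le\eps^4$. Then $k\le t/4000$ and $L^{200}\le d^{2800k}\le s$.

Delete the vertices of degree greater than $L$. There are at most $2dn/L\le n\eta^2$ of them, and by interlacing $N(M)$ drops by no more than this. Next subtract a small positive multiple of $I$ from $M$. This keeps the hypothesis, does not decrease $N(M)$, and makes every principal submatrix nonsingular. Now (H1) holds. Take the splitting of Lemma \ref{lem:fixed}. Since $N(M)\le16X$, it suffices to show $X=O(n\eta^{3/2})$. We may assume $X\ge n\eta^{3/2}$, so that Proposition \ref{prop:flux} applies.

We first bound the contribution of the edges that are not good. By \eqref{eq:balanced}, $|Q_{zy}|h_zh_y=a_{zy}\Gamma^+_{zy}$, and $w_{zy}=\frac12a_{zy}\Gamma_{zy}^+|\hat v_z-\hat v_y|^2$. Applying \eqref{eq:Qform} to each coordinate of $E$ turns \eqref{eq:energy} into
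\[
\sum_{\{z,y\}}a_{zy}\Gamma_{zy}^+\left|\frac{E_z}{h_z}-\frac{E_y}{h_y}\right|^2+\sum_z\pi_z\frac{|E_z|^2}{h_z^2}\le C\eps^2X .
\]
Hence the edges violating \eqref{eq:goodedge} have total flux at most $C\eps^2X$, and the vertices that are not good have $\sum\pi_z\le C\eps^2X$. Recall that $w_z\le\pi_z$ and $F_z\le\Lambda\pi_z/2$. An edge with good ends that violates \eqref{eq:goodedge} has $|\hat v_z-\hat v_y|\le1/5$, and so $F_{zy}\le2w_{zy}$. Adding these contributions to \eqref{eq:flux}, we find
\begin{equation}\label{eq:alledges}
\sum_zw_z+\frac1\Lambda\sum_zF_z\le CZ+C\eps X .
\end{equation}

Next, $\varrho_z=(M\Gamma)_{zz}+\zeta^2M_{zz}-\sum_ya_{zy}\Gamma_{zy}^-$, and $a_{zy}=B_{zy}$ on edges where $\Gamma_{zy}<0$. So \eqref{eq:small} gives $\sum_z|\varrho_z|\le C\eps X$. Finally,
\[
X=\tr(Q\Gamma)\le\sum_z\Bigl(Q_{zz}h_z^2-\sum_{y\sim z}a_{zy}\kappa_{zy}^+\Gamma_{zy}^+\Bigr)=\sum_z(\pi_z+w_z).
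\]
Substituting \eqref{eq:balanced} and \eqref{eq:alledges} gives $X\le C_1Z+C_1\eps X$, with $C_1$ independent of $\eps$. Fix $\eps\le1/(2C_1)$. Then $X^3\le8C_1^3n^2\eta^3X$, that is, $X=O(n\eta^{3/2})=O(n/t^3)$.
\end{proof}

Theorem \ref{thm:main} is the case $j=1$ of the next statement, applied to $\lambda_2I-\tilde A$, to $\lambda_2I-A$, or to the shifted Laplacian.

\begin{theorem}[Detailed Theorem \ref{thm:main}]\label{thm:detailed}
Let $M$ be a Schr\"odinger matrix on a connected $n$-vertex graph of maximum degree $\Delta$ and average degree at most $d$, where $d\ge2$. If $M$ has at most $j$ negative eigenvalues, where $1\le j<n$, then
\[
\dim\ker M\le j\Delta+\frac{Cn}{\log_d^3(n/j)} .
\]
\end{theorem}

\begin{proof}
We may assume that $t=\log_d(n/j)$ is large. Put $s=\lfloor(n/j)^{1/4}\rfloor$. Delete the at most $dn/s$ vertices of degree greater than $s$. Then, as long as some remaining set $S$ with $|S|\le s$ has $M_S\not\succeq0$, delete $S$ and its neighbors. The chosen sets are disjoint with no edges between them, so there are at most $j$ of them. In total at most $dn/s+js(s+1)\le Cn/t^3$ vertices are deleted, and each deletion changes the nullity by at most one.

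Let $U$ be the union of the remaining components on which $M$ is not positive semidefinite. We claim that $M_S\succ0$ for all $S\subseteq U$ with $|S|\le s-1$. If not, some connected such $S$ has $M_S$ semidefinite and singular, with a positive null vector $\phi$. This $S$ is not a whole component, so some $y\in U\setminus S$ has $(M\phi)(y)<0$. Then $M_{S\cup\{y\}}\not\succeq0$, which we have excluded. By Theorem \ref{thm:local}, $M_U$ has nullity at most $Cn/t^3$.

Each of the other components has nullity at most one, by Perron--Frobenius. Let $\phi_1,\dots,\phi_r$ be the positive null vectors of the singular ones. It remains to show that $r\le j\Delta$. This is clear if one of these components is the whole graph. Otherwise connectivity gives $M\phi_i\ne0$ for every $i$.

The bilinear form of $M$ vanishes identically on $\Phi=\mathrm{span}(\phi_i)$. Modulo $\ker M$, such a subspace has dimension at most the number of negative eigenvalues. So $\dim M\Phi\le j$. Choose at most $j$ vertices such that restriction to them is injective on $M\Phi$. Each $M\phi_i$ is nonzero at one of these vertices, which is therefore adjacent to the $i$th component. Hence $r\le j\Delta$.
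\end{proof}

\section{Examples}

\subsection{The Range of Degrees}\label{sec:range}

\paragraph{Maximum Degree.}
Attach $\Delta\ge2$ paths of equal length to a common vertex. Deleting this vertex leaves a principal submatrix of $\tilde A$ whose top eigenvalue has multiplicity $\Delta$. By interlacing, $\lambda_2(\tilde A)$ has multiplicity at least $\Delta-1$. The average degree is below $2$.

\paragraph{Average Degree.}
The following example is the collinearity graph of a Wenger graph, whose spectrum was found in \cite{CLL}. Fix $m\ge2$ and let $q\ge m$ be prime. Consider the Cayley graph of $\mathbb F_q^m$ with generators $a(1,x,\dots,x^{m-1})$, where $a\ne0$ and $x\in\mathbb F_q$. It has $n=q^m$ vertices and degree $q(q-1)\le n^{2/m}$.

Its characters correspond to polynomials $P$ of degree less than $m$, and $P$ has adjacency eigenvalue $q\,\#\{x:P(x)=0\}-q$. So the graph is connected, and $\lambda_2$ comes from the polynomials with exactly $m-1$ roots. Its multiplicity is
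\[
(q-1)\binom q{m-1}=(1-o(1))\frac n{(m-1)!}\qquad(q\to\infty).
\]

\paragraph{Intervals.}
Take a connected $r$-regular graph with second adjacency eigenvalue at most $r/2$, where $r$ is large, and attach a pendant path with two edges to every vertex. The matrix $\tilde A$ of the new graph splits into $3\times3$ blocks, one for each old adjacency eigenvalue $\mu$. The eigenvalues of such a block solve
\[
\Bigl(x-\frac\mu{r+1}\Bigr)\Bigl(x^2-\frac12\Bigr)=\frac x{2r+2}.
\]
Each block has one root $2^{-1/2}+O(1/r)$, and the only larger root is the eigenvalue $1$. So $n/3$ eigenvalues lie within $O(1/r)$ of $\lambda_2$. For $r\ge\log n$ and large $\log_rn$, they all lie in the interval of Theorem \ref{thm:mrs}.

\subsection{Graphs of Large Girth}\label{sec:girth}

Put $\rho=2\sqrt{d-1}$. The spectral measure of $A/\rho$ on the $d$-regular tree is the Kesten--McKay law \cite{McKay}. Its density is comparable to $\sqrt{1-x^2}$ on $[-1,1]$, uniformly in $d\ge3$.

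\begin{prop}
For all integers $s\ge d\ge3$, there are arbitrarily large $d$-regular graphs with a matrix $M=\lambda I-A$ that satisfies the hypothesis of Theorem \ref{thm:local} and has $N(M)\ge cn/\log_d^3s$.
\end{prop}

\begin{proof}
Let $r=\lceil2\log_{d-1}s\rceil$ and let $U_r$ be the Chebyshev polynomial of the second kind. On the tree, $(d-1)^{r/2}U_r(A/\rho)$ is the sum of the distance matrices for the distances $r,r-2,\dots$, so its entries are $0$ or $1$. Hence a unit vector $f$ supported on at most $s$ vertices has $\ip f{U_r(A/\rho)f}\le s(d-1)^{-r/2}\le1$. Markov's inequality for polynomials gives $U_r(x)\ge(r+1)(1-r^2(1-x))$ on $[-1,1]$. It follows that $\ip f{Af}\le\rho(1-1/(2r^2))$.

In a $d$-regular graph of girth greater than $s$, any $s$ vertices induce a forest, which embeds in the tree. So $\lambda=\rho(1-1/(3r^2))$ satisfies the hypothesis. As the girth tends to infinity, the fraction of eigenvalues that are at least $\lambda$ tends to the Kesten--McKay measure of $[1-1/(3r^2),1]$. This is at least $c/r^3$.
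\end{proof}

\subsection{Ramanujan Graphs}\label{sec:ram}

The nonbipartite graphs of Lubotzky, Phillips and Sarnak \cite{LPS} are $d$-regular, have girth at least $\frac23\log_{d-1}n$, and have all nontrivial eigenvalues in $[-\rho,\rho]$. They exist with $d=p+1$ and $n=q(q^2-1)/2$ for primes $p\equiv1\pmod4$ and $q\equiv1\pmod{4p}$. By Linnik's theorem, they include examples in which $t=\log_dn$ is arbitrarily large and $d\ge t^3$. The next statement refines an example of \cite{MRS}.

\begin{prop}
For $C/\log_d^2n\le\theta<1$ and large $n$, these graphs have at least $cn\theta^{3/2}$ adjacency eigenvalues in $[(1-\theta)\lambda_2,\lambda_2]$.
\end{prop}

\begin{proof}
Let $l=\lceil K_0/\sqrt\theta\rceil$ for a large constant $K_0$, and put
\[
\Phi(x)=\frac{1-T_l(x)}{l^2(1-x)},\qquad P(x)=(x-1+\theta)\Phi(x)^4 .
\]
On $[-1,1]$ we have $0\le\Phi\le\min\{1,2/(l^2(1-x))\}$, and $\Phi\ge1/2$ when $1-x\le l^{-2}$. So the Kesten--McKay integral of $P$ is at least $c\theta l^{-3}-Cl^{-8}\theta^{-3/2}\ge c'\theta^{5/2}$.

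The degree of $P$ is less than the girth, so this integral equals $\frac1n\tr P(A/\rho)$. The eigenvalue $d$ contributes at most $d^{O(l)}/n\le n^{-1/2}$, which is negligible. On $[-1,1]$ we have $P\le\theta$, and $P\le0$ to the left of $1-\theta$. Thus at least $cn\theta^{3/2}$ eigenvalues lie in $[(1-\theta)\rho,\rho]$. They all lie in the stated interval because $\lambda_2\le\rho$.
\end{proof}

\section{Open Problems}

\subsection*{The Order of the Multiplicity}
Theorem \ref{thm:main} gives the optimal range of degrees for sublinear multiplicity, but we have not shown that its rate is optimal. By Section \ref{sec:girth}, a better rate cannot come from improving Theorem \ref{thm:local}. The examples there have many eigenvalues close together, whereas a matching example for Theorem \ref{thm:main} needs them to coincide.

\begin{openprob}
Let $\delta(t)$ be the largest limiting value of the multiplicity of $\lambda_2$ divided by $n$, over connected graphs of maximum degree at most $n^{1/t}$. Our results give $e^{-O(t\log t)}\le\delta(t)\le O(t^{-3})$. Does $\delta(t)$ decay polynomially?
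\end{openprob}

\subsection*{Intervals at Intermediate Degrees}
For the interval of Theorem \ref{thm:mrs} and regular graphs, Theorem \ref{thm:window} is sharp when $d\ge(\log_dn)^3$.

\begin{openprob}
What is the least growth rate of $d$ for which this interval contains $O(n(\log t/t)^{3/2})$ eigenvalues in every connected simple $d$-regular graph, where $t=\log_dn$?
\end{openprob}

\begin{thebibliography}{JTYZZ21}

\bibitem[ABS15]{ABS} S.~Arora, B.~Barak and D.~Steurer. Subexponential algorithms for unique games and related problems. \emph{J. ACM} 62, 2015.

\bibitem[BB24]{BB} I.~Balla and M.~Buci\'c. Equiangular lines via improved eigenvalue multiplicity. arXiv:2409.16219.

\bibitem[Car85]{Carne} T.~K.~Carne. A transmutation formula for Markov chains. \emph{Bull. Sci. Math.} 109, 1985.

\bibitem[CLL14]{CLL} S.~M.~Cioab\u a, F.~Lazebnik and W.~Li. On the spectrum of Wenger graphs. \emph{J. Combin. Theory Ser. B} 107, 2014.

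\bibitem[For02]{Forster} J.~Forster. A linear lower bound on the unbounded error probabilistic communication complexity. \emph{J. Comput. System Sci.} 65, 2002.

\bibitem[FHSZ24]{FHSZ} M.~Fraczyk, B.~Hayes, M.~Sudan and Y.~Zhao. Spectral non-concentration near the top for unimodular random graphs. arXiv:2401.07165.

\bibitem[GL13]{GL} S.~Gou\"ezel and S.~P.~Lalley. Random walks on co-compact Fuchsian groups. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 46, 2013.

\bibitem[HSZZ22]{HSZZ} M.~Haiman, C.~Schildkraut, S.~Zhang and Y.~Zhao. Graphs with high second eigenvalue multiplicity. \emph{Bull. Lond. Math. Soc.} 54, 2022.

\bibitem[Hol95]{vdH} H.~van der Holst. A short proof of the planarity characterization of Colin de Verdi\`ere. \emph{J. Combin. Theory Ser. B} 65, 1995.

\bibitem[JTYZZ21]{JTYZZ} Z.~Jiang, J.~Tidor, Y.~Yao, S.~Zhang and Y.~Zhao. Equiangular lines with a fixed angle. \emph{Ann. of Math.} 194, 2021.

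\bibitem[LOT14]{LOT} J.~R.~Lee, S.~Oveis Gharan and L.~Trevisan. Multiway spectral partitioning and higher-order Cheeger inequalities. \emph{J. ACM} 61, 2014.

\bibitem[LPS88]{LPS} A.~Lubotzky, R.~Phillips and P.~Sarnak. Ramanujan graphs. \emph{Combinatorica} 8, 1988.

\bibitem[McK81]{McKay} B.~D.~McKay. The expected eigenvalue distribution of a large regular graph. \emph{Linear Algebra Appl.} 40, 1981.

\bibitem[MRS21]{MRS} T.~McKenzie, P.~M.~R.~Rasmussen and N.~Srivastava. Support of closed walks and second eigenvalue multiplicity of the normalized adjacency matrix. arXiv:2007.12819; conference version in \emph{STOC} 2021.

\bibitem[Var62]{Varga} R.~S.~Varga. \emph{Matrix Iterative Analysis}. Prentice-Hall, 1962.

\end{thebibliography}

\appendix
\section{Proof of the interval bound}\label{app:window}

Here no fixed point is needed. When $\lambda_2$ is large, every entry of $A/\lambda_2$ is small, and this already forces a large flux.

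\begin{proof}[Proof of Theorem \ref{thm:window}]
Write $\lambda=\lambda_2$ and $t=\log_\Delta n$. Put $\Lambda=d=\Delta$ and $\eta=\max\{\theta,(8000K/t)^2\}$. We may assume $\lambda\ge1$ and $\eta\le\eps^4$, since otherwise the bound is trivial. Then $k\le t/4000$ and $L^{200}\le\Delta^{2000k}\le\sqrt n$.

If some set $S$ of at most $\sqrt n$ vertices has $\lambda_1(A_S)>\lambda$, delete it and its neighbors. The remaining graph then has top eigenvalue at most $\lambda$, as otherwise $A$ would have two eigenvalues above $\lambda$. At most $(\Delta+1)\sqrt n\le Cn/t^3$ vertices are deleted. By interlacing, it suffices to count the eigenvalues of the remaining graph that are at least $(1-\eta)\lambda$.

On that graph take $B=A/\lambda$, $Q=I$, $M=I-B$, $h\equiv1$ and $\zeta=\eta$. Then (H1)--(H3) hold, $\psi_\alpha=p(B)\one_\alpha$ and $\Gamma=p(B)^2$. The count we want is at most $16X$. We may assume $X\ge n\eta^{3/2}$. By \eqref{eq:small},
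\[
X-C\eps X\le\tr(B\Gamma)\le\sum_{z,y}B_{zy}\Gamma_{zy}^+ .
\]
A ball of radius $2k$ has at most $L^{200}$ vertices, so the restriction of $B$ to it has norm at most $1$. We divide the terms of the last sum into three classes.

\medskip\noindent\emph{Edges with an end that is not good.}
Let $Y$ be the set of vertices that are not good. By \eqref{eq:energy}, $\sum_{z\in Y}|v_z|^2\le C\eps^2X$. Each $\psi_\alpha$ is supported in a ball of radius $k$. So these edges contribute at most
\[
2\sum_\alpha\ip{\one_Y|\psi_\alpha|}{B|\psi_\alpha|}\le2\sum_\alpha\|\one_Y\psi_\alpha\|\,\|\psi_\alpha\|\le C\eps X .
\]

\medskip\noindent\emph{Edges with $\kappa_{zy}>1/2$.}
The entries $\Gamma_{zz}=(p(B)^2)_{zz}$ and $(\Gamma^2)_{zz}=(p(B)^4)_{zz}$ can be computed within the ball of radius $2k$ around $z$. Since $|p|\le2$ on $[-1,1]$, it follows that $(\Gamma^2)_{zz}\le4\Gamma_{zz}$. So these edges contribute at most
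\[
\frac2\lambda\sum_{z,y}\frac{\Gamma_{zy}^2}{|v_z||v_y|}\le\frac2\lambda\sum_z\frac{(\Gamma^2)_{zz}}{|v_z|^2}\le\frac{8n}\lambda .
\]

\medskip\noindent\emph{The remaining edges.}
These have good ends and $|\hat v_z-\hat v_y|\ge1$, so they are good. They also satisfy $B_{zy}\Gamma_{zy}^+\le2w_{zy}$. By \eqref{eq:flux} they contribute at most $CZ+C\eps X$.

\medskip
Altogether $X\le8n/\lambda+CZ+C\eps X$. Fix $\eps$ small enough to absorb the last term. Since $Z=(n^2\eta^3X)^{1/3}$, we obtain $X\le Cn(1/\lambda+\eta^{3/2})$, which is the claimed bound.
\end{proof}

\end{document}
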